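# Hausdorff dimension of linear forms with a prescribed uniform exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set of real $m\times n$ matrices whose uniform exponent of Diophantine approximation equals a given number $w>n/m$. Bugeaud, Cheung and Chevallier asked for its Hausdorff dimension. Das, Fishman, Simmons and Urbański expressed this dimension as a supremum over a class of piecewise linear maps, and evaluated it when $m+n=3$. We compute it for every $w$ whenever $n>m$, and in particular for one linear form in any number of variables. In that case it equals $n-2+n/w$ when $w\ge \frac12(n+2+\sqrt{n^2+4})$, and
$$n-\left(\frac{\sqrt{w-n}+\sqrt{w^2+2w-n}}{w+1}\right)^2$$
otherwise. For $2\le m<n$ there are three phases. The last one, in which the dimension is $m(n-2)+(m+n-1)/w$, is established for all $m$ and all $n\ge3$. The square roots come from the disappearance of the fixed points of a homographic recursion, a mechanism that we borrow from Sénizergues' work on random gluings of metric spaces.

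## 1 Introduction

Let us start from Dirichlet's theorem. For a real $m\times n$ matrix $A$, seen as a system of $m$ linear forms in $n$ variables, the *uniform exponent* $\widehat\omega(A)$ is the supremum of the numbers $w$ such that
$$\|Ax+p\|\le Q^{-w},\qquad 0<\|x\|\le Q$$
has a solution $(p,x)\in\mathbb Z^m\times\mathbb Z^n$ for all large $Q$. Dirichlet's theorem gives $\widehat\omega(A)\ge n/m$, and equality holds for almost every $A$. Matrices with a larger exponent are singular in the sense of Khintchine. The dimension of the set of all singular matrices was found in [3, 4, 6, 5].

The finer question of the dimension at a given exponent $w$ goes back to Baker [1]. For one linear form, his work and that of Rynne [11] place it between $n-2+\frac nw$ and $n-2+\frac{2(n+1)}{w+1}$. In [2], Bugeaud, Cheung and Chevallier state the general question as their Problem 2, and obtain the exact value for $m+n=3$ and large exponents. In [5], Das, Fishman, Simmons and Urbański complete the case $m+n=3$. For other sizes with $n\ge2$ they compute the packing dimension, while their results on the Hausdorff dimension are asymptotic. For instance, it is $m(n-2)+\Theta(1/w)$ as $w\to\infty$. The problem is still recorded as unsettled in [7].

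The purpose of this paper is to solve it when there are more variables than forms. Throughout, $m\ge1$, $n\ge2$ and $n/m<w<\infty$, and we write
$$d=m+n\qquad\text{and}\qquad \varepsilon=mw-n>0 .$$

**Definition of the sets and main results.** Let $\mathcal M^*$ be the set of matrices $A$ such that $Ax\notin\mathbb Z^m$ for every non-zero $x\in\mathbb Z^n$. The other matrices have an infinite exponent. The two sets of [2, Problem 2] are
$$S(w)=\{A\in\mathcal M^*:\widehat\omega(A)=w\}\qquad\text{and}\qquad S^+(w)=\{A\in\mathcal M^*:\widehat\omega(A)\ge w\}.$$
For $m=1$ we set $w_0=\frac12(n+2+\sqrt{n^2+4})$ and
$$c_*(w)=\begin{cases}\left(\dfrac{\sqrt{w-n}+\sqrt{w^2+2w-n}}{w+1}\right)^2&\text{if } w<w_0,\\[3mm] 2-\dfrac nw&\text{if } w\ge w_0.\end{cases}$$
For $m\ge2$ we set $w_1=\frac{(d-1)^2}{md-1}$ and $w_0=\frac{d-1}m$, so that $n/m<w_1<w_0$, and
$$c_*(w)=\begin{cases}\left(\dfrac{\sqrt{mw-n}+\sqrt{dw}}{w+1}\right)^2&\text{if } w\le w_1,\\[3mm] \dfrac{(m-1)(d-1)}{d-1-w}&\text{if } w_1<w<w_0,\\[3mm] 2m-\dfrac{d-1}w&\text{if } w\ge w_0.\end{cases}$$

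**Theorem 1.** *Suppose either that $n>m$, or that $n\ge3$ and $w\ge w_0$. Then*
$$\dim_H S(w)=\dim_H S^+(w)=mn-c_*(w).$$

For $(m,n)=(1,2)$ this is the formula of [5]. For one form in $n\ge3$ variables, it shows that the classical lower bound $n-2+n/w$ is the true dimension for $w\ge w_0$, and gives the value below that threshold.

**Hypotheses of the theorem.** When $n>m$, every $w\in(n/m,\infty)$ is covered. When $m\ge n\ge3$, the theorem leaves out the interval $(n/m,w_0)$, which has length less than $1$. It says nothing about $n=2\le m$, nor about simultaneous approximation ($n=1$).

**Motivations.** Theorem 1 is a counterpart, for the uniform exponent, of the Jarník–Besicovitch theorem. It also answers a question on best approximations. For $3\le k\le N$, let $\Gamma_{N,k}$ be the set of totally irrational linear forms in $N$ variables whose best approximation vectors eventually lie in a sublattice of $\mathbb Z^{N+1}$ of rank $k$. Schleischitz [12, Theorem 1.3] proved that, with $(m,n)=(1,k-1)$,
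$$\dim_H\{A\in\mathcal M^*:\widehat\omega(A)>N\}\le\dim_H\Gamma_{N,k}-(N-k+1)\le\dim_HS^+(N).$$
He evaluated both sides for $k=3$ and conjectured that they always coincide. Since $c_*$ is continuous, this follows from Theorem 1. As $k<w_0<k+1$ here, we obtain the following values.

**Corollary 2.** *For $3\le k<N$ we have $\dim_H\Gamma_{N,k}=N-2+\frac{k-1}N$. For $N\ge3$ we have*
$$\dim_H\Gamma_{N,N}=N-\left(\frac{1+\sqrt{N^2+N+1}}{N+1}\right)^2.$$

**Indications on the proofs.** The variational principle of [5] turns the problem into the minimisation of an average cost over piecewise linear maps $P=(P_1,\dots,P_d)$. To solve it, we follow the scheme by which Sénizergues [14] computed the dimension of the leaves of a random gluing of metric spaces. There, the upper bound comes from exponents that obey a homographic recursion, and the dimension is the parameter at which the fixed points of the recursion disappear. The lower bound comes from a construction whose logarithmic scales grow geometrically, with an optimised ratio. No result of [14] is needed here.

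The difficulty in our setting is that the $d$ coordinates of $P$ can split and merge in arbitrary patterns, so that there is no obvious recursion. We introduce a non-decreasing potential $U$, which grows at a definite rate except in two configurations. Each visit to one of these configurations gives one step of a recursion for the single quantity $U/P_2$.

**Related methods.** The maps $P$ originate in the parametric geometry of numbers of Schmidt and Summerer [13] and Roy [10]. Potential functions were used to bound their cost in [5], and later by Marnat [8] and Mirzadeh [9] for other Diophantine sets. The maps used for our lower bound are instances of the standard templates of [5], and a similar one-parameter optimisation appears in [2]. Our main contribution is the upper bound.

**Plan of the paper.** Section 2 recalls the variational principle and fixes notation. Section 3 studies the potential. The upper bounds are proved in Section 4 and the lower bound in Section 5. Elementary computations are postponed to the Appendix.

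## 2 General framework

### 2.1 The variational principle

For $q\ge0$, let $L_A(q)=(L_1(q),\dots,L_d(q))$ be the logarithms of the successive minima of the lattice
$$\{(e^q(Ax+p),x):p\in\mathbb Z^m,\ x\in\mathbb Z^n\}.$$
The function $L_1$ is non-decreasing, and it is bounded exactly when $Ax+p=0$ has a non-zero integer solution. Together with [5, Theorem 3.3], this gives
$$A\in\mathcal M^*\iff L_1(q)\to\infty,\qquad\qquad \limsup_{q\to\infty}\frac{L_1(q)}q=\frac1{\widehat\omega(A)+1}.\tag{1}$$

A *system* is a continuous map $P:[0,\infty)\to\mathbb R^d$, piecewise linear with locally finitely many pieces, such that

1. $P_1\le\dots\le P_d$ and $P_1(q)+\dots+P_d(q)=mq$;
2. all the slopes of the $P_k$ lie in $[0,1]$;
3. on every open interval where $P_k<P_{k+1}$, the function $P_1+\dots+P_k$ is convex with integer slopes.

Its *cost* $C$ and its *average cost* $\bar c(P)$ are defined by
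$$C(0)=0,\qquad C'=\sum_{i,j\,:\,P_i<P_j}(1-P_i')\,P_j',\qquad \bar c(P)=\limsup_{q\to\infty}\frac{C(q)}q .$$

**Theorem 3** (Das, Fishman, Simmons and Urbański [5, Theorem 4.6]). *Let $\mathcal B$ be a Borel family of continuous maps $[0,\infty)\to\mathbb R^d$, invariant under bounded perturbations. Then*
$$\dim_H\{A:L_A\in\mathcal B\}=\sup\{mn-\bar c(P):P\in\mathcal B\text{ is a system}\}.$$

The change of variables from the notation of [5] is given in Appendix A.1.

### 2.2 Some notation

Let $P$ be a system.

- A time is *regular* if $P$ is affine near it. Derivatives are always taken at regular times. At such a time, a *cluster* is a maximal set of indices whose coordinates are equal. These coordinates have the same slope, and the sum of their slopes is an integer. Note that $\sum_jP_j'=m$ and $\sum_j(1-P_j')=n$.

- We set $\Delta_i=P_{i+1}-P_i$ and
$$G_k=\sum_{j>k}(P_j-P_k)=\sum_{i=k}^{d-1}(d-i)\Delta_i .$$
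In particular $G_1=mq-dP_1$ and $G_d=0$.

- At a regular time we define the non-negative integers
$$\mu_k=\sum_{j\,:\,P_j>P_k}P_j'\qquad\text{and}\qquad\nu_k=\sum_{j\,:\,P_j>P_k}(1-P_j').$$
Then
$$C'=\sum_{k=1}^{d-1}(1-P_k')\mu_k\qquad\text{and}\qquad G_k'=(1-P_k')\mu_k-P_k'\nu_k.\tag{2}$$

- A time, regular or not, is a *meeting time* if $P_1=P_2$. It is *of type I* if $P_2=P_d$, and *of type II* if $P_1=P_{d-1}$.

- We write $x^+=\max(x,0)$ and
$$c_0=2m-\frac{d-1}w=m+\frac{\varepsilon-m+1}w .$$

### 2.3 The function $c_*$ as a minimum

For $0\le r<1$, let
$$h(r)=\frac1{w+r}\left(mw+\frac{\varepsilon r}{1-r}+\big(\varepsilon-(m-1)(1-r)\big)^+\right).$$

**Lemma 4.** *Suppose that $w>1$. Then $c_*(w)=\min h$, and this is a continuous function of $w$. Moreover:*

*(i) If $w\ge w_0$, then $c_*=h(0)=c_0\le\varepsilon+m-1$.*

*(ii) If $w<w_0$ and $m=1$, then $\varepsilon<c_*\le c_0$. The minimum is attained at $r=1-\varepsilon/v$, where $v=\sqrt{c_*\varepsilon}$.*

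*(iii) If $w<w_0$ and $m\ge2$, then $\varepsilon<c_*\le m$. The minimum is attained at $r=1-\varepsilon/v$, where $v=\min(\sqrt{c_*\varepsilon},\,m-1)$.*

The proof is in Appendix A.2. Remark that $w>1$ under the hypotheses of Theorem 1.

## 3 Study of a potential

### 3.1 Definition

A *weight* is a vector $\lambda\in[0,1]^{d-1}$ with $\lambda_1=\lambda_2=1$ and $\sum_k\lambda_k=n$. Its partial sums $\Lambda_i=\lambda_1+\dots+\lambda_i$ satisfy
$$\Lambda_i\ge\max(2,\,i-m+1)\qquad\text{for }2\le i\le d-1.\tag{3}$$
When $m=1$ or $n\ge3$, the *standard weight* is given by $\lambda_k=0$ for $4\le k\le m+2$ and $\lambda_k=1$ otherwise.

Given a system and a weight, we set
$$U=C-nP_1-\sum_{k=1}^{d-1}\lambda_kG_k\qquad\text{and}\qquad V=C-m(q-P_1).$$
Since $nP_1+G_1=m(q-P_1)$, we have
$$V=U+\sum_{k=2}^{d-1}\lambda_kG_k.\tag{4}$$
Hence $V\ge U+G_2$ for every weight, and $V\ge U+G_2+G_3$ for the standard one. By (2),
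$$U'=\sum_{k=1}^{d-1}\Big(\lambda_kP_k'\nu_k+(1-\lambda_k)(1-P_k')\mu_k\Big)-nP_1',\tag{5}$$
and every term of the sum is non-negative.

### 3.2 Growth of the potential

We say that a weight has *rate* $\kappa\ge0$ if the following holds for every system, at every regular time with $P_1<P_d$: we have $U'\ge0$, and $U'\ge\kappa P_2'$ unless the time is of type I or II.

**Lemma 5.** *The standard weight has rate $1$ if $m=1$, rate $0$ if $n=3$, and rate $n-2$ if $n\ge4$. If $(m,n)=(2,3)$ and $\xi\in[0,1]$, the weight $(1,1,\xi,1-\xi)$ has rate $1-\xi$.*

*Proof.* Consider the cluster of the index $2$. Let $g$ be its largest element, $l$ the sum of its slopes and $l+a$ its size. Write $\mu=\mu_2$ and $\nu=\nu_2$, so that $\mu+\nu=d-g$. If $l\ge1$, then $1-P_2'=\frac alP_2'$.

**Case $P_1=P_2$.** Here $g=l+a\le d-1$, $l+\mu=m$ and $a+\nu=n$. If $l=0$, then (5) gives $U'\ge0=P_2'$. Suppose that $l\ge1$. Keeping only the terms $k\le g$ in (5), we get
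$$U'\ge(H-n)P_2',\qquad\text{where}\quad H=\Lambda_g\nu+(g-\Lambda_g)\frac{a\mu}l .$$
If $m=1$, then $H-n=g(d-g)-n=(g-1)(n-g)$. This is at least $1$, except in type II, where it vanishes.

Now take $n\ge3$ and the standard weight.

- If $g=2$, then $a\le1$ and $H-n\ge n-2$.
- If $3\le g\le m+2$, then $\Lambda_g=3$ and $\mu\ge a-2$. For $a\le2$ we have $H\ge3n-6$. For $a\ge3$ we have $g-3\ge l$, so $H\ge3(n-a)+a(a-2)\ge3n-6$ again. Thus $H-n\ge2n-6\ge0$, and $2n-6\ge n-2$ when $n\ge4$.
- If $g>m+2$, then $\Lambda_g=g-m+1=a-\mu+1$. As $l\le m-1$ whenever $\mu\ge1$, we get $H\ge\Lambda_g\nu+a\mu$. For $\mu\ge2$ this gives $H\ge2n$. For $\mu\in\{0,1\}$ it gives $H-n\ge(g-m)(d-g-1)$. These two factors add up to $n-1$, so their product is at least $n-2$, except in type II, where it vanishes.

Finally, take $(m,n)=(2,3)$ and the weight $(1,1,\xi,1-\xi)$. For $g=2$ we still have $H-n\ge1$. For $(g,l)=(3,1),(3,2),(4,1),(4,2)$, the values of $H-n$ are $1-\xi$, $1+2\xi$, $0$, $0$. The last two cases are of type II.

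**Case $P_1<P_2$.** Here $P_1'\in\{0,1\}$, so the term $k=1$ of (5) equals $nP_1'$, and $U'\ge0$. To prove the rate we may assume that $l\ge1$ and $g\le d-1$. We have $g=l+a+1$, $l+\mu\le m$ and $a+\nu\ge n-1$, and
$$U'\ge HP_2',\qquad\text{where now}\quad H=(\Lambda_g-1)\nu+(g-\Lambda_g)\frac{a\mu}l .$$
For the standard weight there are three possibilities.

- If $\mu=0$, which is always so when $m=1$, then (3) gives $H\ge\max(1,g-m)(d-g)\ge n-1$.
- If $a\le1$, then $H\ge\nu\ge n-2$.
- If $a\ge2$ and $\mu\ge1$, then $g-\Lambda_g=\min(g-3,m-1)\ge l$, so $H\ge\nu+a\ge n-1$.

For the weight $(1,1,\xi,1-\xi)$ we have $H\ge\nu\ge1$ unless $\nu=0$. In that case $l=\mu=1$, $g=4$ and $a=2$, so $H=2$. ∎

## 4 Upper bounds

Upper bounds on the dimension correspond to lower bounds on the cost. In this section, $P$ is a system satisfying the following hypothesis.

**Hypothesis $H_{w,c}$.** *We have $w>1$, $0<c<2m$ and $P_1(q)\to\infty$. For all large $q$, we have $(w+1)P_1(q)\le q$ and $C(q)\le cq$.*

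For large $q$, it implies that
$$G_1\ge\varepsilon P_1>0.\tag{6}$$
In particular, for each weight of Lemma 5, the function $U$ is eventually non-decreasing, hence bounded below.

There are arbitrarily large meeting times. Otherwise $P_1$ would eventually be convex and unbounded with integer slopes, and so would eventually have slope $1$.

There are also arbitrarily large times at which $P_2=P_3$. Otherwise the same argument gives $P_1+P_2\ge q-O(1)$. At meeting times we would then have $P_1\ge q/2-O(1)$, contradicting $w>1$.

### 4.1 Upper bound for $w\ge w_0$

Given a large time $\tau$, let $s$ be the last meeting time in $[0,\tau]$ and $s'$ the first one in $[\tau,\infty)$. Put $y=P_1(s)$ and $y'=P_1(s')$. All these quantities tend to infinity with $\tau$.

**Lemma 6.** *Suppose either that $\tau$ is of type I, or that $P_2(\tau)=P_3(\tau)$ and the weight is standard. Then*
$$U(s)+(\varepsilon+m-1-c)\,y+w(c_0-c)\,y'\le0.\tag{7}$$
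*If moreover $m=1$ or $c\le m$, then*
$$U(s)+\varepsilon y+\big(\varepsilon y'-(m-1)(y'-y)\big)^+\le cy+(c-m)wy'.\tag{8}$$

*Proof.* Let $t=s'-(y'-y)$. By convexity, $P_1$ is constant on $[s,t]$ and has slope $1$ on $[t,s']$. On $(s,s')$ we have $(1-P_1')\mu_1=m(1-P_1')$, so
$$V'=\sum_{k\ge2}(1-P_k')\mu_k .$$
By (2), the functions $V$, $V-G_2$ and $V-G_3$ are non-decreasing on $[s,s']$. On $[t,s']$ we also have $G_k'\le\mu_k\le m-1$ for every $k$.

Define $\Phi=G_2$ on $[\tau,s']$. On $[s,\tau]$, put $\Phi=0$ in the first case of the lemma and $\Phi=G_3$ in the second. Then $\Phi$ is continuous and non-negative, $V-\Phi$ is non-decreasing, and $\Phi'\le m-1$ on $[t,s']$. Since $G_1=G_2$ at meeting times, (4) and (6) give
$$V(s)-\Phi(s)\ge U(s)+G_2(s)\ge U(s)+\varepsilon y .$$
Write $G_2(s')=\varepsilon y'+z$, with $z\ge0$. We obtain
$$V(t)\ge U(s)+\varepsilon y+\Phi(t)\ge U(s)+\varepsilon y+\big(z+\varepsilon y'-(m-1)(y'-y)\big)^+ .$$
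On the other hand $ms'=dy'+G_2(s')$, so $t=wy'+y+z/m$. Therefore
$$V(t)\le ct-m(t-y)=cy+(c-m)wy'+\frac{c-m}m\,z .$$
Since $\frac{c-m}m\le1$, these two bounds give (8) with the positive part replaced by its argument. That inequality is (7). If $m=1$, it is also (8). If $c\le m$, we get (8) by discarding $z$ in both bounds. ∎

**Proposition 7.** *Suppose that $m=1$ or $n\ge3$. Under Hypothesis $H_{w,c}$, we have $c\ge\min(c_0,\varepsilon+m-1)$.*

*Proof.* Take the standard weight and apply (7) along a sequence of times $\tau\to\infty$ with $P_2(\tau)=P_3(\tau)$. If the conclusion failed, we would get $U(s)\to-\infty$. But $U$ is bounded below. ∎

### 4.2 Upper bound for $n>m$ and $w<w_0$

Below $w_0$ one excursion is no longer enough, and we have to follow how $U$ accumulates from one excursion to the next.

**Proposition 8.** *Suppose that $n>m$ and $w<w_0$. Under Hypothesis $H_{w,c}$, we have $c\ge c_*(w)$.*

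#### 4.2.1 An idea of the proof

This paragraph is only a guide. Take $m=1$ and $c<c_0$. Imagine that the meeting times form a sequence $(s_j)$, with a time of type I between any two of them. Put $y_j=P_1(s_j)$ and $v_j=\varepsilon+U(s_j)/y_j$.

Each excursion increases $U$ by at least $\varepsilon y_j$, so $v_{j+1}\ge\varepsilon+v_jy_j/y_{j+1}$. Long excursions would keep $v_j$ small, but (7) limits their length: it reads $w(c_0-c)y_{j+1}\le(c-v_j)y_j$. Hence $v_j<c$ and
$$v_{j+1}\ge F_c(v_j),\qquad\text{where}\quad F_c(v)=\varepsilon+\frac{w(c_0-c)\,v}{c-v}.$$
As in [14, Section 4.2], this can go on forever only if $F_c$ has a fixed point in $(0,c)$. The fixed point equation is
$$v^2-\big(c(w+1)-w\big)v+c\varepsilon=0,$$
and for $w<w_0$ it has a positive root exactly when $c\ge c_*$.

For a general system we apply one step of the recursion near the lower limit of $U/P_2$. By Lemma 5, this limit is approached along times of type I or II. It remains to show that type II does no better than type I.

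#### 4.2.2 Choice of the weight

For $m=1$ we use the standard weight. For $m\ge2$, we associate with a weight the numbers $\theta_i=\Lambda_i(d-i)-n$. Then $\theta_1=m-1$ and $\theta_{d-1}=0$. By (3),
$$\theta_i\ge d-i\quad\text{for }2\le i\le m,\qquad\theta_i\ge(i-m)(d-i-1)\quad\text{for }m<i\le d-1.\tag{9}$$
In particular, $\theta_i\ge(n-i)^+$ for all $i\ge2$. We say that the weight has *gain* $\beta\in(0,1]$ if $\theta_i\ge\beta(d-i)$ for $2\le i\le d-2$. Finally, we set
$$\eta(c)=c(w+1)-n-2\varepsilon\qquad\text{and}\qquad D(c)=(n-c)(1+\varepsilon).$$

**Lemma 9.** *Suppose that $2\le m<n$ and $w<w_0$. One of the weights of Lemma 5 has a rate $\kappa$ and a gain $\beta$ such that*
$$\eta(c_*)\le\kappa\qquad\text{and}\qquad\eta(c_*)^2\le4\beta\varepsilon D(c_*).$$

This is checked in Appendix A.2. We use such a weight from now on.

#### 4.2.3 Times of type II

Assume that $c<n$. On an interval where $P_{d-1}<P_d$, the function $P_d$ is concave with slopes in $\{0,1\}$, and the pairs $(i,d)$ contribute exactly $nP_d'$ to $C'$. Such an interval is bounded. Otherwise $P_d$, which tends to infinity, would have slope $1$ on it, and we would get $C(q)\ge nq-O(1)$.

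Let $\tau$ be a large time of type II and put $y'=P_2(\tau)$. By (6),
$$P_d(\tau)\ge(1+\varepsilon)y'.\tag{10}$$
Let $\sigma<\tau$ be the last time before $\tau$ at which $P_{d-1}=P_d$. It tends to infinity with $\tau$. By concavity, there is $t\in(\sigma,\tau]$ such that $P_d$ has slope $1$ on $[\sigma,t]$ and is constant on $[t,\tau]$.

**Lemma 10.** *Suppose that $m=1$. There is a meeting time $s\le\tau$, tending to infinity with $\tau$, such that (8) holds with $y=P_1(s)$, and $U(\tau)\ge U(s)+\varepsilon y$.*

*Proof.* Since $m=1$, exactly one cluster moves at each regular time. On $[\sigma,t]$ it is $\{d\}$. Let $y=P_1(t)=P_1(\sigma)$, and let $s\le\sigma$ be the first time at which $P_1=y$. The function $P_1$ is not convex near $s$, so $s$ is a meeting time.

For $i<d$, the sum $P_1+\dots+P_i$ has positive slope just before $s$ and zero slope just before $t$. So $\Delta_i$ vanishes somewhere on $[s,t]$. Now $\Delta_i$ decreases only when $i$ is the largest index of the moving cluster, and then at speed at most $1$. At such times of $[s,t]$, formula (5) gives $U'=d-i$. Hence
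$$U(\tau)\ge U(t)\ge U(s)+\sum_{i=1}^n(d-i)\Delta_i(s)\ge U(s)+\varepsilon y .$$

Next, the definition of $U$ and the identity $t=dy+G_1(t)$ give
$$0\ge C(t)-ct=U(t)+(n-cd)y+\sum_{i=1}^n(i-c)(d-i)\Delta_i(t).$$
The coefficients $(i-c)(d-i)$ are concave in $i$. The first is $(1-c)n$ and the last is $n-c\ge(1-c)n$, so all of them are at least $(1-c)n$. The $\Delta_i(t)$ add up to $P_d(\tau)-y$, and $\Delta_n(t)\ge P_d(\tau)-y'$. The sum is therefore at least
$$(1-c)n(y'-y)+(n-c)\big(P_d(\tau)-y'\big).$$
By (10) and $n-c\ge2-c>0$, we conclude that
$$0\ge U(s)+\varepsilon y-cy+(1-c)ny'+(2-c)\varepsilon y' .$$
Since $n+\varepsilon=w$, this is (8). ∎

**Lemma 11.** *Suppose that $2\le m<n$ and $c\le m$, and put $y=P_2(\sigma)$. Then*
$$U(\tau)\ge U(\sigma)+\beta\varepsilon y\qquad\text{and}\qquad D(c)\,y'\le\frac{cn}m\,y-U(\sigma).$$

*Proof.* Let $Z=C-nP_d$, so that
$$Z-U=\sum_{i=1}^{d-2}\theta_i\Delta_i\ge0.\tag{11}$$
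In particular $Z(\tau)=U(\tau)$. On $(\sigma,\tau)$, the derivative $Z'$ is the contribution to $C'$ of the pairs not involving $d$, so $Z'\ge0$.

Let $s$ be the first meeting time in $[\sigma,\tau]$. On $(\sigma,s)$, the pairs $(1,j)$ and $(2,j)$ give
$$Z'\ge(1-P_1')(m-P_1'-P_d')+\sum_{j=3}^{d-1}(P_j'-P_2').$$
There $P_1',P_d'\in\{0,1\}$. As $m\ge2$, the first term is at least $P_d'-P_1'$. Thus $Z'\ge(G_2+\Delta_1)'$. Since also $Z'\ge0$, the function $Z-\beta(G_2+\Delta_1)$ is non-decreasing on $[\sigma,s]$.

At time $\sigma$ this function is at least $U(\sigma)$. This follows from (11), the definition of the gain, and the facts that $\theta_1\ge1$ and $\Delta_{d-1}(\sigma)=0$. Using (6), we get the first inequality:
$$U(\tau)=Z(\tau)\ge Z(s)\ge U(\sigma)+\beta G_2(s)\ge U(\sigma)+\beta\varepsilon y .$$

For the second, we have $ct\ge C(t)\ge Z(\sigma)+nP_d(\tau)$ and $t=\sigma+P_d(\tau)-P_d(\sigma)$. With (10), this gives
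$$D(c)\,y'\le(n-c)P_d(\tau)\le c\big(\sigma-P_d(\sigma)\big)-Z(\sigma).$$
At time $\sigma$, by (9) and (11),
$$m(\sigma-P_d)=nP_1+\sum_{i=1}^{d-1}(n-i)\Delta_i\le nP_2+\sum_{i=2}^{d-1}(n-i)\Delta_i\le ny+Z-U .$$
Since $c\le m$ and $Z-U\ge0$, the second inequality follows. ∎

#### 4.2.4 The fixed point argument

*Proof of Proposition 8.* Suppose that $c<c_*$. By Lemma 4, $c<c_0<2$ if $m=1$, and $c<m$ if $m\ge2$. In both cases $c<n$. Put
$$u=\liminf_{q\to\infty}\frac{U(q)}{P_2(q)}\ge0,$$
and let $\kappa$ be the rate of our weight, with $\kappa=1$ if $m=1$.

**Step 1: $u<\kappa$.** If $m=1$, we apply (7) along times at which $P_2=P_3$ and get
$$u\le c-\varepsilon<c_0-\varepsilon=1+\frac\varepsilon w-\varepsilon<1 .$$
If $m\ge2$, consider a large meeting time $s$ and put $y=P_1(s)$. By (4), and since $s\ge(w+1)y$,
$$U(s)\le V(s)-G_2(s)\le(c-2m)s+(m+d)y\le\eta(c)\,y .$$
So $u\le\eta(c)<\eta(c_*)\le\kappa$.

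**Step 2: reduction to times of type I or II.** There are arbitrarily large times of type I or II, since otherwise $U\ge\kappa P_2-O(1)$, contradicting Step 1.

Let $q$ be large with $U(q)<\kappa P_2(q)$, and let $\tau$ be the last time of type I or II in $[0,q]$. Then
$$U(\tau)\le U(q)-\kappa\big(P_2(q)-P_2(\tau)\big),$$
which implies $U(\tau)/P_2(\tau)\le U(q)/P_2(q)$. Hence $U(\tau)/P_2(\tau)\to u$ along some sequence of times $\tau\to\infty$, which we may take all of the same type.

**Step 3: type I, or type II with $m=1$.** In both cases there are meeting times $s\to\infty$ and numbers $y=P_2(s)\le P_2(\tau)\le y'$ that satisfy (8) and
$$U(\tau)\ge U(s)+\varepsilon y .$$
In type II, this is Lemma 10. In type I, we use Lemma 6 and the monotonicity of $V$ on $[s,s']$, which gives $U(\tau)=V(\tau)\ge V(s)\ge U(s)+\varepsilon y$.

The quantity $U(s)+\varepsilon y$ is eventually positive, and $\liminf U(s)/y\ge u$. We divide by $y'$ and pass to a subsequence along which $y/y'\to r\in[0,1]$. This gives
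$$u\ge(u+\varepsilon)r\qquad\text{and}\qquad mw+(u+\varepsilon)r+\big(\varepsilon-(m-1)(1-r)\big)^+\le c(w+r).$$
The first inequality forces $r<1$ and $u+\varepsilon\ge\varepsilon/(1-r)$. The second then gives $c\ge h(r)\ge c_*$, a contradiction.

**Step 4: type II with $m\ge2$.** The same passage to the limit in Lemma 11 gives some $r\in[0,1]$ with
$$u\ge(u+\beta\varepsilon)r\qquad\text{and}\qquad0<D(c)\le\Big(\frac{cn}m-u\Big)r .$$
Eliminating $r$, we find
$$u\Big(\frac{cn}m-D(c)-u\Big)\ge\beta\varepsilon D(c).$$
Since $c\le m$, we have $n-c+c/m\ge n-m+1\ge2$. Therefore
$$\frac{cn}m-D(c)=c(w+1)-n-\varepsilon\Big(n-c+\frac cm\Big)\le\eta(c).$$
So $u(\eta(c)-u)\ge\beta\varepsilon D(c)>0$. This requires $\eta(c)>0$ and $\eta(c)^2\ge4\beta\varepsilon D(c)$. As $\eta$ is increasing and $D$ is decreasing, we get $\eta(c_*)^2>4\beta\varepsilon D(c_*)$, contradicting Lemma 9. ∎

## 5 Lower bound

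We now build a system for which the estimates on excursions of type I are equalities.

**Proposition 12.** *Suppose that $w>1$ and $0\le r\le\frac{n-1}{n-1+\varepsilon}$. There is a system $P$ such that*
$$P_1(q)\to\infty,\qquad\limsup_{q\to\infty}\frac{P_1(q)}q=\frac1{w+1}\qquad\text{and}\qquad\bar c(P)=h(r).$$

*Proof.* Choose a sequence $(y_j)_{j\ge0}$ such that
$$y_0=1,\qquad y_{j+1}\ge\Big(1+\frac\varepsilon{n-1}\Big)y_j,\qquad\frac{y_j}{y_{j+1}}\to r .$$
If $r>0$, we can take $y_j=r^{-j}$. Put $s_j=(w+1)y_j$ and $t_j=wy_{j+1}+y_j$.

**Construction.** On $[0,s_0]$, let $P_1=P_2=\min(mq/d,1)$. After $s_0$, let $P_1$ be equal to $y_j$ on $[s_j,t_j]$ and have slope $1$ on $[t_j,s_{j+1}]$. Then $P_1\le q/(w+1)$ for $q\ge s_0$, with equality at each $s_j$.

Set $M(q)=(mq-P_1(q))/(d-1)$. For $q\ge s_0$, this function is non-decreasing and larger than $P_1$, and $M(s_j)=y_j+\varepsilon y_j/(d-1)$. The line $y_j+q-s_j$ meets $M$ at the time
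$$p_j=s_j+\frac{\varepsilon y_j}{n-1}\le t_j,$$
and at a height at most $y_{j+1}$. Let $p_j'\in[p_j,s_{j+1})$ be the last time at which $M=y_{j+1}$. We define
$$P_2(q)=\begin{cases}y_j+q-s_j&\text{on }[s_j,p_j],\\ M(q)&\text{on }[p_j,p_j'],\\ y_{j+1}&\text{on }[p_j',s_{j+1}],\end{cases}$$
and, for all $q\ge0$,
$$P_3=\dots=P_d=\frac{mq-P_1-P_2}{d-2}.$$

We have $P_1\le P_2\le M$ and $G_2=(d-1)(M-P_2)$, so the coordinates are ordered. All slopes lie in $[0,1]$ because $m\le d-2$. The intervals where $P_1<P_2$ are the $(s_j,s_{j+1})$, and on each of them $P_1$ has slope $0$ and then $1$. The intervals where $P_2<P_3$ are $(d/m,p_0)$ and the $(p_j',p_{j+1})$. On each of them, the slope of $P_1+P_2$ is non-decreasing with values in $\{0,1\}$. Hence $P$ is a system.

**Computation of the cost.** On $(s_j,s_{j+1})$ we have $C'=m(1-P_1')+V'$. Here $V'=0$ before $p_j'$, and $V'=m-P_1'=G_2'$ after $p_j'$.

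Between $t_j$ and $t_{j+1}$, the derivative $C'$ thus takes its values among $0,\ m-1,\ m,\ 2m$, in this order. So $C$ is convex on $[t_j,t_{j+1}]$, and $\bar c(P)=\limsup_jC(t_j)/t_j$.

We also have $V(s_{j+1})-V(s_j)=G_2(s_{j+1})=\varepsilon y_{j+1}$ and
$$V(t_j)-V(s_j)=(d-1)\big(M(t_j)-y_{j+1}\big)^+=\big(\varepsilon y_{j+1}-(m-1)(y_{j+1}-y_j)\big)^+ .$$
Therefore
$$C(t_j)=mwy_{j+1}+\varepsilon(y_1+\dots+y_j)+\big(\varepsilon y_{j+1}-(m-1)(y_{j+1}-y_j)\big)^++V(s_0).$$
Since $(y_1+\dots+y_j)/y_{j+1}\to r/(1-r)$, we obtain $C(t_j)/t_j\to h(r)$. ∎

*Proof of Theorem 1.* By (1), the sets $S(w)$ and $S^+(w)$ are defined by conditions on $L_A$ that are Borel and invariant under bounded perturbations. Theorem 3 applies to both.

For the lower bound, it suffices to check that the minimiser $r$ of $h$ given by Lemma 4 is allowed in Proposition 12. If $w\ge w_0$, then $r=0$. Otherwise $r=1-\varepsilon/v$, and the condition reads $v\le n-1+\varepsilon$. For $m=1$ it holds because $v<c_*\le c_0<1+\varepsilon$. For $2\le m<n$ it holds because $v\le m-1$. Hence $\dim_HS(w)\ge mn-c_*(w)$.

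For the upper bound, let $P$ be a system with $P_1\to\infty$ and $\limsup P_1(q)/q\le1/(w+1)$. Suppose that $\bar c(P)<c<c_*(w)$. Then Hypothesis $H_{w',c}$ holds for every $w'<w$ close enough to $w$.

- If $w\ge w_0$, we apply Proposition 7 and let $w'\to w$. By Lemma 4(i), this gives $c\ge c_*(w)$.
- If $w<w_0$, Proposition 8 and the continuity of $c_*$ give the same inequality.

This contradiction shows that $\bar c(P)\ge c_*(w)$, so $\dim_HS^+(w)\le mn-c_*(w)$. As $S(w)\subset S^+(w)$, the theorem follows. ∎

## A Appendix

### A.1 From templates to systems

In [5], the lattice attached to $A$ at time $t$ is $\{(e^{t/m}(Ax+p),e^{-t/n}x)\}$. Multiplying it by $e^{t/n}$ gives our lattice at time $q=td/(mn)$.

A template in the sense of [5, Section 4] is an ordered piecewise linear map $(f_1,\dots,f_d)$ with slopes in $[-1/n,1/m]$ and constant sum. Where $f_k<f_{k+1}$, the function $f_1+\dots+f_k$ is required to be convex, with slopes of the form $\ell/m-(k-\ell)/n$ for integers $0\le\ell\le m$ with $0\le k-\ell\le n$.

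After a bounded translation we may assume that $\sum_kf_k=0$. We then put $P_k(q)=f_k(t)+t/n$. The slope bounds become $0\le P_k'\le1$, the sum becomes $mq$, and the slope $\ell/m-(k-\ell)/n$ becomes $\ell$. The bounds on $\ell$ follow from the first two properties. So templates with zero sum correspond exactly to systems.

Suppose that the clusters, in increasing order, have slope sums $l_1,l_2,\dots$ and sizes $l_1+a_1,l_2+a_2,\dots$. The local contraction rate of [5, Definition 4.5] is then $mn-\sum_{i<j}a_il_j$, which equals $mn-C'$. The lower average contraction rate is thus $mn-\bar c(P)$, as stated in Theorem 3.

### A.2 Computations

*Proof of Lemma 4.* The function $h$ is jointly continuous in $(r,w)$. It tends to infinity as $r\to1$, locally uniformly in $w$. So its minimum exists and is continuous in $w$.

Put $v=\varepsilon/(1-r)\in[\varepsilon,\infty)$. For every real $c$,
$$(w+r)\big(h(r)-c\big)=\psi_c(v)-c(w+1)+n,\qquad\psi_c(v)=v+\frac{c\varepsilon}v+\varepsilon\Big(1-\frac{m-1}v\Big)^+.\tag{12}$$
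For $m=1$, the inequality $c_0\le\varepsilon$ reads $w^2-(n+2)w+n\ge0$, that is, $w\ge w_0$.

Suppose that $w\ge w_0$. Then $\varepsilon\ge m-1$, so $h(0)=c_0$. For $m\ge2$ we have $c_0\le\varepsilon+1$ because $w>1$. Hence $c_0\le\varepsilon+m-1$ for every $m$. It follows that
$$\psi_{c_0}(v)=v+\varepsilon+\frac{\varepsilon(c_0-m+1)}v$$
is non-decreasing on $[\varepsilon,\infty)$. By (12), $h\ge c_0$, which proves (i).

Suppose now that $w<w_0$, and let $c=\min h$. We have $h(0)=c_0$ if $m=1$ and $h(0)=m$ if $m\ge2$. In both cases $h(0)>\varepsilon$. By (12), the minimisers of $h$ correspond to those of $\psi_c$, and
$$c(w+1)-n=\min\psi_c .$$
If $c\le\varepsilon$, then $\psi_c$ is increasing, so $c=h(0)>\varepsilon$, which is absurd. Thus $c>\varepsilon$.

For $m=1$, the minimum of $\psi_c$ is at $v=\sqrt{c\varepsilon}$, so $c(w+1)=w+2\sqrt{c\varepsilon}$. Solving for $\sqrt c$ gives $c=c_*(w)$.

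For $m\ge2$, the function $\psi_c$ is increasing on $[m-1,\infty)$, since $\varepsilon(c-m+1)\le\varepsilon<(m-1)^2$. Its minimum is therefore at $v=\min(\sqrt{c\varepsilon},m-1)$. If $c\varepsilon\le(m-1)^2$, then
$$c(w+1)=n+2\sqrt{c\varepsilon}.\tag{13}$$
In this case $(w+1)v^2=\varepsilon(n+2v)$ with $v\le m-1$. So $(w+1)(m-1)^2\ge\varepsilon(n+2m-2)$, which is $w\le w_1$. If $c\varepsilon>(m-1)^2$, then
$$c(w+1)=d-1+\frac{c\varepsilon}{m-1}.\tag{14}$$
In this case $c=(m-1)(d-1)/(d-1-w)$, and the inequality $c\varepsilon>(m-1)^2$ becomes $w>w_1$. Solving (13) for $\sqrt c$ in the first case, we find $c=c_*(w)$ in both. ∎

*Proof of Lemma 9.* Write $c=c_*$, $\eta=\eta(c)$ and $D=D(c)$. Recall that $\varepsilon<c\le m$, so that $D\ge1$.

If $w\le w_1$, then (13) gives
$$\eta=2\sqrt{c\varepsilon}-2\varepsilon\le\frac c2\le\frac m2\qquad\text{and}\qquad\eta^2=4\varepsilon w(m-c).$$
Moreover,
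$$w(m-c)=(n+\varepsilon)\Big(1-\frac cm\Big)\le(1+\varepsilon)\Big(n-\frac{cn}m\Big)\le D .$$

If $w>w_1$, then (14) gives $\eta=m-1+\frac{c\varepsilon}{m-1}-2\varepsilon\ge2\sqrt{c\varepsilon}-2\varepsilon>0$. Here $\varepsilon>(m-1)^2/m$, so
$$\eta\le m-1-\varepsilon\,\frac{m-2}{m-1}\le\frac{2(m-1)}m\le\frac m2\qquad\text{and}\qquad\eta^2\le\frac{4\varepsilon}m\le2\varepsilon D .$$

In both cases $\eta\le m/2$ and $\eta^2\le4\varepsilon D$.

Suppose that $n\ge4$. The standard weight has rate $n-2\ge m/2$. It has gain $1$: the inequality $\theta_i\ge d-i$ for $2\le i\le d-2$ follows from (9) when $i\ne m+1$, and $\theta_{m+1}=2n-3\ge n-1$. So this weight is suitable.

The only remaining pair is $(m,n)=(2,3)$. For $\xi\le\frac12$, the weight $(1,1,\xi,1-\xi)$ has $\theta_2=3$ and $\theta_3=1+2\xi$. It thus has gain $\frac12+\xi$ and rate $1-\xi$. Here $w=(3+\varepsilon)/2$ and
$$D-2w(2-c)=2c+\varepsilon-3 .$$

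- If $w>w_1$ or $2c+\varepsilon\ge3$, then $\eta\le1$ and $\eta^2\le2\varepsilon D$. We take $\xi=0$.
- Otherwise $c<\frac32$, so $\eta<\frac34(5+\varepsilon)-3-2\varepsilon<\frac34$. Also $c=\min h\ge2w/(w+1)>1$. Hence $w(2-c)\le\frac32(1+\varepsilon)(2-c)\le\frac34D$, which gives $\eta^2\le3\varepsilon D$. We take $\xi=\frac14$. ∎
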